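\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}\newcommand{\E}{\mathbb{E}}\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cR}{\mathcal{R}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Cross}{\mathrm{Cross}}\newcommand{\Conn}{\mathrm{Conn}}\newcommand{\Piv}{\mathrm{Piv}}
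\newcommand{\dist}{\mathrm{dist}}\newcommand{\diam}{\mathrm{diam}}

\title{Nodal lines of the mollified Gaussian free field\\ converge to SLE$_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h$ be the Gaussian free field in a simply connected planar domain, with boundary values $\lambda$ and $-\lambda$ on two complementary arcs. Let $f_\eps$ be the smooth Gaussian field obtained by averaging $h$ against a non-negative mollifier supported at scale $\eps$. We prove that the nodal line of $f_\eps$ which crosses the domain converges in probability to the level line of $h$, and hence in law to SLE$_4$. The mollifier need not have any symmetry. To this end, we show that crossing probabilities of the lattice free field do not depend on how the field is smoothed, up to a power of the ratio of the scales. This estimate comes from a cancellation around pivotal points, produced by reversing the sign of the field in a disc.
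\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Earlier results on nodal lines and the contribution of this paper}

The nodal lines of a smooth planar Gaussian field are expected to have a scaling limit that depends only on how fast correlations decay \cite{BS,We}. The published theory consists of estimates. Write the field as $q*W$, where $W$ is the white noise. When $q$ decays fast, one has box-crossing bounds \cite{BG} and a sharp phase transition at level zero \cite{RV,MV,Riv}. Rivera \cite{Riv} obtains the latter from a superconcentration bound for the level at which a crossing appears, and this approach was freed from positive correlations in \cite{MRV}. When $q$ decays slowly, box-crossing bounds and subcritical decay rates are known \cite{Mui,MS}, and the convergence of crossing probabilities is left open in \cite{Mui}.

We determine the limit at the far end of this range, where $q(x)$ decays like $|x|^{-1}$. The field is then a mollified Gaussian free field (GFF). Crossing thresholds no longer concentrate, and the expected limit is SLE$_4$ (see for instance \cite{CS}). Schramm and Sheffield proved that the interfaces of the \emph{lattice} GFF converge to SLE$_4$ \cite{SS1} and constructed the level lines of the continuum field \cite{SS2}; see also \cite{Dub}. Related theorems are known for Ginzburg--Landau fields \cite{Mil} and for metric graphs \cite{ALS}. In all these models, signs are read from the very variables that enjoy the Markov property. A mollified field is not Markov, and to our knowledge the convergence of its nodal lines was open for every mollifier.

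Our main result, Theorem \ref{t:main}, proves this convergence. It rests on a universality statement for crossing probabilities, Theorem \ref{t:key}, which lets us transfer the theorem of Schramm and Sheffield. The proof uses neither the FKG inequality nor any symmetry of the mollifier. Several of its ingredients come from earlier work.
\begin{itemize}
\item Interpolating between two models and looking for a cancellation at pivotal points is the strategy proposed by Beffara \cite{Bef} for Bernoulli percolation. There the cancellation must beat a polynomial number of pivotal points. Here their expected number is bounded (Lemma \ref{l:piv}), so any power saving is enough.
\item Separating arms, and coupling inside a circuit made of four faces, go back to Kesten \cite{Kes} and to Garban, Pete and Schramm \cite{GPS}. We implement them with Cameron--Martin shifts, in the spirit of the barriers of \cite{SS1}. Counting good scales around a point is as in \cite{GM}.
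\item Bounding four-arm events by counting clusters is the idea of Aizenman, Kesten and Newman \cite{AKN}, and of Garban's appendix to \cite{SSm}.
\item Lemma \ref{l:circ} uses an exploration martingale, as in \cite{DL}. Tightness of crossing heights for the lattice field itself is studied in \cite{FX}.
\end{itemize}
We do not treat mollifiers that change sign or have unbounded support, such as the spectral cut-off of \cite{Riv2}. Nor do we say anything about fields with fast decay, whose expected limit is SLE$_6$.

\subsection{Setting and statement of the main result}

The GFF is normalised by the Dirichlet form $\int|\nabla u|^2$, and $\lambda=\sqrt{\pi/8}$. We write $B(x,r)$ and $A(x;r,r')$ for closed discs and annuli, and $E^\delta$ for the closed $\delta$-neighbourhood of $E$. A path is \emph{positive} for a function $F$ if $F>0$ along it, and \emph{negative} if $F<0$. A \emph{circuit} is a Jordan curve; a circuit in an annulus is understood to lie in its interior and to surround its hole.

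\begin{condition}[Mollifier]\label{c:moll}
The functions $\rho_\eps(x,y)$ on $D\times D$ are smooth and non-negative. For each compact $U\subset D$ there is $\Lambda<\infty$ such that, for $x\in U$ and $\eps$ small,
\[
\int\rho_\eps(x,y)\,dy=1,\qquad \rho_\eps(x,y)=0\ \text{ if }|x-y|>\Lambda\eps,\qquad \rho_\eps+\eps|\nabla_x\rho_\eps|\le\Lambda\eps^{-2}.
\]
\end{condition}

If $h$ is a GFF in $D$, we put $f_\eps(x)=\int\rho_\eps(x,y)h(y)\,dy$. The basic example is the convolution of $h$ with $\eps^{-2}\rho(\cdot/\eps)$, for any smooth compactly supported probability density $\rho$. Condition \ref{c:moll} is preserved by conformal maps $\phi$, through $\rho_\eps(\phi(x),\phi(y))|\phi'(y)|^2$. It is therefore no loss to state the result in the unit disc $\D$. We first recall the limiting object.

\begin{theorem}[\cite{SS2,Dub,WW}]\label{t:level}
Split $\partial\D$ into two arcs $\partial_-$ and $\partial_+$. Let $h$ be the GFF with boundary values $-\lambda$ on $\partial_-$ and $b\ge\lambda$ on $\partial_+$. There is a simple curve $\gamma$, determined by $h$, that joins the common endpoints of the arcs and meets $\partial\D$ nowhere else, with the following property. Given $\gamma$, the field is a GFF in each of the two domains $D_\pm$ bounded by $\gamma$ and $\partial_\pm$, with its original values on $\partial_\pm$ and the value $\pm\lambda$ on $\gamma$. The curve is an SLE$_4(b/\lambda-1)$, and so an SLE$_4$ when $b=\lambda$.
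\end{theorem}

Since $f_\eps$ is only specified away from the boundary, we observe it in $\D_\eta=B(0,1-\eta)$. Curves are compared in the uniform distance modulo parametrisation.

\begin{theorem}\label{t:main}
Let $h$ and $\gamma$ be as in Theorem \ref{t:level} with $b=\lambda$, and assume Condition \ref{c:moll}. For every $\delta\in(0,1)$ there is $\eta_0>0$ such that, for each $\eta\in(0,\eta_0)$ and all sufficiently small $\eps$, the following holds with probability at least $1-\delta$.
\begin{enumerate}
\item Exactly one component of $\{f_\eps=0\}\cap\D_\eta$ meets $\partial\D_\eta$ and has diameter greater than $\delta$.
\item This component is an arc at distance less than $\delta$ from $\gamma$.
\end{enumerate}
\end{theorem}

The theorem will be deduced from the next proposition, which says that the height gap $\lambda$ of the continuum field is also felt by the smooth one.

\begin{proposition}\label{p:barrier}
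Let $h$ be a GFF with constant boundary value $b\ge\lambda$ in a bounded simply connected domain $D$, and assume Condition \ref{c:moll}. For every compact $E\subset D$ and $\beta>0$ there is a compact $E'\subset D$ such that
\[
\liminf_{\eps\to0}\Prob\big[\{f_\eps>0\}\cap E'\text{ contains a circuit surrounding }E\big]\ge1-\beta .
\]
\end{proposition}

In Section \ref{s:key} we state Theorem \ref{t:key} and derive it from four lemmas, which are proved in Section \ref{s:lemmas}. Section \ref{s:end} contains the proofs of Proposition \ref{p:barrier} and Theorem \ref{t:main}. The standard facts (A1)--(A5) are collected in the appendix.

\section{The key estimate: Theorem \ref{t:key}}\label{s:key}

\subsection{Lattice fields and kernels}

Let $\T$ be the triangular lattice of mesh one. We identify a function on $\T$ with its piecewise affine interpolation, and put $\|u\|^2=(u,u)=\int|\nabla u|^2$. For bounded $V\subset\R^2$, the lattice GFF $h^V$ is the standard Gaussian vector of the space of functions vanishing on $\T\setminus V$. In this section and the next, all free fields are lattice fields and ``harmonic'' means discrete harmonic. We fix constants $\Lambda,\Lambda'$. Other constants may depend on them, but never on the scales.

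\begin{definition}
Let $K\ge1$. A \textbf{$K$-kernel} on a region is a family $k=(k_z)_{z\in\T}$ of smooth non-negative functions on that region such that
\[
\sum_zk_z=1,\qquad k_z=0\text{ outside }B(z,K),\qquad k_z+K|\nabla k_z|\le\Lambda K^{-2}.
\]
We write $kh=\sum_zh(z)k_z$. A field $h$ is \textbf{flat at scale $r$ on $V$} if $h=h^{V'}+m$, where $V'\supset V$ and $m$ is deterministic with $|\nabla m|\le\Lambda'/r$ on $V$.
\end{definition}

Flatness puts no restriction on the size of $m$. Below, $k$ is always a $K$-kernel on the region under discussion.

\subsection{Crossing probabilities do not depend on the kernel}

Let $\cT$ be the interior of a face of $\T$. Let $E_1\subset\cT$ be a closed Jordan domain and $E_2\subset\cT$ a circuit surrounding it. Let $U\subset\cT$ be a compact neighbourhood of the closed region bounded by $E_2$. Fix $\delta_0>0$ such that $E_1^{2\delta_0}$ and $E_2^{2\delta_0}$ are disjoint and interior to $U$. For an integer $R$, let $\Cross_\delta(F)$ be the event that $F$ has a positive path in $RU$ from $RE_1^\delta$ to $RE_2^\delta$.

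\begin{theorem}\label{t:key}
Let $h=h^{R\cT}+b$ with $b\in\R$. There are $\theta>0$ and $C<\infty$, independent of $R$ and $K$, such that for all $K$-kernels $k,k'$ on $RU$ and all $\delta\in[0,\delta_0]$,
\[
\Prob[\Cross_\delta(kh)]\le\Prob[\Cross_{\delta+N^{-\theta}}(k'h)]+CN^{-\theta},\qquad\text{where }N=R/K .
\]
\end{theorem}

\subsection{Circuits of bounded height}

The first lemma takes the place of box-crossing estimates. The values of $kh$ at scale $r$ spread over a range of order $\log(r/K)$, yet there are circuits on which they remain bounded.

\begin{lemma}\label{l:circ}
For every $\beta>0$ there is $M$ such that, for all $y$ and $r\ge K$, the set $\{|kh^{B(y,8r)}|<M\}$ contains a circuit in $A(y;r,3r/2)$ with probability at least $1-\beta$.
\end{lemma}

\subsection{Pivotal discs and pinched points}

Let $\Sigma$ have diameter at most $10\tau$ and let $V\supset\Sigma^\tau$. A $[0,1]$-valued function $Y$ of sets $O\subset V$ is \textbf{admissible} if it depends only on $O\setminus\Sigma^\tau$ and on the partition of this set by the components of $O$, and does not increase when classes of the partition merge. With $O=\{kh>0\}\cap V$, $y\in\Sigma$ and $\sigma\le\tau$, put
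\[
\Piv(y,\sigma)=Y(O\setminus B(y,\sigma))-Y(O\cup B(y,\sigma)).
\]

\begin{lemma}\label{l:piv}
If $Y$ is admissible, $h$ is flat at scale $\tau$ on $\Sigma^\tau$, and $K\le\sigma\le\tau$, then
\[
\int_\Sigma\E[\Piv(y,\sigma)]\,dy\le C\sigma^2 .
\]
\end{lemma}

A point $y$ is \textbf{$(s,s')$-pinched} for $F$ if $A(y;s,s')$ is crossed by two distinct components of $\{F>0\}\cap A(y;s,s')$, or by two distinct components of $\{F<0\}\cap A(y;s,s')$.

\begin{lemma}\label{l:pinch}
For all $s'\in(0,1]$ and $\beta>0$ there is $s\in(0,s'/1000)$ with the following property. Suppose that $h$ is flat at scale $r$ on $B(x_0,60r)$ and $K\le sr$. Then, with probability at least $1-\beta$, the $(sr,s'r)$-pinched points of $kh$ in $B(x_0,50r)$ are covered by discs of total diameter at most $\beta r$.
\end{lemma}

\subsection{Cancellation at one scale}\label{ss:canc}

Fix $x_1,x_2\in RU$, and let $\Conn(F)$ be the event that $F$ has a positive path from $x_1$ to $x_2$ in $RU$. Let $k,k'$ be $K$-kernels that agree outside $B(v,K)$, and put
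\[
J=\one_{\Conn(k'h)}-\one_{\Conn(kh)} .
\]
A loop \emph{separates} $x_1$ from $x_2$ if its winding numbers around them differ modulo $2$. Let $X$ be the indicator of the event that one of $kh,k'h$ satisfies $\Conn$ and the other has a negative loop separating $x_1$ from $x_2$. Then $X\le|J|$.

\begin{lemma}\label{l:canc}
For every $\beta>0$ there are $c,r_*>0$ with the following property. Let $r\ge r_*K$, and let $B(v,100r)\subset RU$ contain neither $x_1$ nor $x_2$. Let $h=h^{B(v,100r)}+m$, where $m$ is deterministic, harmonic in $B(v,100r)$, and satisfies $|\nabla m|\le\Lambda'/r$ on $B(v,60r)$. Then there are an event $\cR$ and a random variable $p\in[0,1]$, both determined by the values of $h$ outside $B(v,r/2)$, such that
\[
\Prob[\cR]\ge1-\beta,\qquad \E[pJ]=0,\qquad \E[pX]\ge c\,\E[X\one_\cR].
\]
\end{lemma}

\subsection{Proof of Theorem \ref{t:key}}

We may assume that $N$ is large. The exponent $\theta\le1/10$ is chosen at the end.

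\medskip\noindent\textit{Step 1: replacing the terminals by points.}
Put $s=RN^{-\theta}/10$ and $H=C_0\log N$. By (A3) we can choose $C_0$ so that, for any given $K$-kernel,
\begin{equation}\label{e:sup}
|kh|<H\ \text{ on }RU\quad\text{with probability at least }1-N^{-10}.
\end{equation}
Take a smooth $g$ with values in $[0,H]$, equal to $H$ within distance $2s$ of $RE_1^\delta\cup RE_2^\delta$ and to zero beyond distance $4s$, with $|\nabla^jg|\le CHs^{-j}$ for $j=1,2$. Fix $x_i\in RE_i$. On the event in \eqref{e:sup}, $k(h+g)$ is positive within distance $s$ of $RE_1^\delta\cup RE_2^\delta$, and
\[
\Cross_\delta(kh)\ \Longrightarrow\ \Conn(k(h+g))\ \Longrightarrow\ \Cross_{\delta+N^{-\theta}}(kh).
\]
From now on we write $h$ for $h+g$. It suffices to show that the probabilities of $\Conn(kh)$ and $\Conn(k'h)$ differ by $O(N^{-\theta})$.

\medskip\noindent\textit{Step 2: interpolation.}
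Let $(\chi_v)_{v\in K\Z^2}$ be a smooth partition of unity, with $\chi_v$ supported in $B(v,K)$ and $|\nabla\chi_v|\le C/K$. For $\omega\in\{0,1\}^{K\Z^2}$, the formula
\[
k^\omega=\sum_v\chi_v\big(\omega_vk'+(1-\omega_v)k\big)
\]
defines a $K$-kernel with constant $C\Lambda$. Let $J_v$ be the change in $\one_{\Conn(k^\omega h)}$ when $\omega_v$ is switched from $0$ to $1$. Taking the $\omega_v$ to be independent Bernoulli variables of parameter $t$ and differentiating in $t$, we see that it is enough to prove, for each fixed $\omega$,
\begin{equation}\label{e:goal}
\sum_v|\E[J_v]|\le CN^{-\theta}.
\end{equation}
There are $O(N^2)$ relevant points $v$. If $v$ is within $s/2$ of $x_1$ or $x_2$, or lies outside the curve $RE_2$, then $\Prob[J_v\ne0]\le2N^{-10}$ by \eqref{e:sup}. We discard these points.

\medskip\noindent\textit{Step 3: the total influence.}
The field is flat at scale $\tau=s/H$. Cover the remaining points by $O((R/\tau)^2)$ squares $\Sigma$ of side $\tau$, and apply Lemma \ref{l:piv} in each with $Y$ the indicator that $x_1$ and $x_2$ are not connected. Since $|J_v|\le\Piv(y,3K)$ for $y\in B(v,K)$, we get
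\begin{equation}\label{e:total}
\sum_v\E|J_v|\le C(R/\tau)^2\le CN^{3\theta}.
\end{equation}

\medskip\noindent\textit{Step 4: cancellation over many scales.}
Fix $v$, write $J=J_v$, and let $X$ be as in Subsection \ref{ss:canc}. We claim that there is $c_1\in(0,1/4]$, depending only on $\Lambda$, such that
\begin{equation}\label{e:gain}
|\E[J]|\le CN^{-c_1}\E|J|+CN^{-4}.
\end{equation}
Together with \eqref{e:total}, this gives \eqref{e:goal} for $\theta=c_1/4$.

First, $\Prob[X\ne|J|]\le2N^{-10}$. Indeed, if the bound in \eqref{e:sup} holds and $\Conn$ fails, the positive cluster of $x_1$ is enclosed by $RE_2$. By (A5) its boundary consists of smooth circuits. One of them, pushed to the negative side, separates $x_1$ from $x_2$.

Put $L=200$, $r_i=L^iK$ and $B_i=B(v,100r_i)$, so that $B_{i-1}=B(v,r_i/2)$. Let $n$ be the largest integer with $r_n\le KN^{1/2}$. Replace $g$ inside $B_n$ by its harmonic extension. This adds a function of norm at most $CHr_n^2s^{-2}\le N^{-1/2}$. By (A1), it multiplies the law by a density equal to $1+O(N^{-1/4})$ outside an event of probability $O(N^{-10})$ under either law. So it is enough to prove \eqref{e:gain} after this replacement.

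Let $\cF_i$ be generated by $h$ outside $B_i$, let $m_i$ be the harmonic part of $h$ in $B_i$, and put $\Theta_i=r_i\sup_{B(v,60r_i)}|\nabla m_i|$. We have $m_i=m_n+\sum_{i\le l<n}(m_l-m_{l+1})$, with independent terms. By (A2), $\sum_{i\le n}\Theta_i$ is at most twice a sum of $n+1$ independent variables with uniform Gaussian tails. Hence there is a universal $\Lambda'$ such that
\[
\Prob\big[\Theta_i>\Lambda'\text{ for at least }n/4\text{ indices }i\big]\le L^{-10n}.
\]
Choose $\beta$ with $2\beta^{1/4}=L^{-10}$, and then $i_0$ with $L^{i_0}\ge r_*$. For $i_0\le i\le n$, apply Lemma \ref{l:canc} conditionally on $\cF_i$ whenever $\Theta_i\le\Lambda'$, to obtain $\cR_i$ and $p_i$. Otherwise put $\cR_i=\emptyset$ and $p_i=0$. Both are $\cF_{i-1}$-measurable. Successive conditioning shows that the probability of having $n/4$ indices with $\Theta_i\le\Lambda'$ at which $\cR_i$ fails is at most $2^n\beta^{n/4}=L^{-10n}$. Thus at least $n/2-i_0$ of the events $\cR_i$ occur, except with probability $O(N^{-5})$.

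The variables $p_l$ and $\one_{\cR_l}$ with $l>i$ are $\cF_i$-measurable. Moreover,
\[
\E[p_iJ\mid\cF_i]=0,\qquad\E\big[X(1-p_i)(1+c\one_{\cR_i})\mid\cF_i\big]\le\E[X\mid\cF_i].
\]
Removing the factors one at a time, starting from the smallest scale, we obtain
\[
\E\Big[J\prod_i(1-p_i)\Big]=\E[J],\qquad\E\Big[X\prod_i(1-p_i)(1+c\one_{\cR_i})\Big]\le\E[X].
\]
Therefore $|\E[J]|\le(1+c)^{i_0-n/2}\,\E[X]+O(N^{-5})$, which is \eqref{e:gain}.\qed

\section{Proofs of the lemmas of Section \ref{s:key}}\label{s:lemmas}

\subsection{Proof of Lemma \ref{l:circ}}

We first show that no connected set can concentrate its harmonic measure on places where the field oscillates a lot. Call \emph{blocks} the closed squares of a grid of mesh $K$. Let $h=h^V$, and let $X_Q$ be the seminorm attached in (A3) to the block $Q$; we set $X_Q=0$ if $Q\not\subset V$. For a closed, connected, unbounded set $\cA$, let $\mu_{z,\cA}$ be the law of the block in which the simple random walk from $z$ first comes within distance $20K$ of $\cA$. For $j\ge5$ put
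\[
\Phi_j(x)=\sup\sum_Q\mu_{z,\cA}(Q)X_Q(h),
\]
where the supremum is over $z\in B(x,2^jK)$ and all $\cA$ with $2^jK\le\dist(z,\cA)<2^{j+1}K$.

\begin{lemma}\label{l:harm}
$\E[\Phi_j(x)]\le C$, uniformly in $j$, $x$ and $V$.
\end{lemma}

\begin{proof}
By (A4), each measure $\mu$ in the supremum satisfies $\max_Q\mu(Q)\le C2^{-cj}$. By (A3) and the Cauchy--Schwarz inequality, $\sum_Q\mu(Q)X_Q(u)\le C2^{-cj/2}\|u\|$. Gaussian concentration then shows that $\Phi_j(x)$ has Gaussian deviations from its mean on the scale $2^{-cj/2}$.

Let $a_j=\sup_x\E[\Phi_j(x)]$. Run the walk until its distance to $\cA$ drops below $2^jK$. By (A4), it has then travelled more than $2^{j+l}K$ with probability at most $C2^{-cl}$. The Markov property of the walk gives
\[
\Phi_j(x)\le a_{j-1}+C\sum_{l\ge0}2^{-cl}\max_{x'}\big(\Phi_{j-1}(x')-a_{j-1}\big)_+ ,
\]
where $x'$ ranges over a net of $C4^l$ points. The maximum has mean at most $C2^{-cj/2}\sqrt{l+1}$. Hence $a_j\le a_{j-1}+C2^{-cj/2}$. The same decomposition, with $X_Q$ in place of $\Phi_{j-1}$, shows that $a_5\le C$.
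\end{proof}

\begin{proof}[Proof of Lemma \ref{l:circ}]
Fix a small $\eta>0$. A circuit in $A(y;r,3r/2)$ can be assembled from lengthwise crossings of a bounded number of $2\eta r\times r$ rectangles. In suitable coordinates, each is the rectangle $[-\eta r,\eta r]\times[-r/2,r/2]$ in the middle of a square $S=[-r,r]^2\subset B(y,8r)$. By (A2), the harmonic part of the field in $S$ is tight near this rectangle. So it suffices to show that, for $h=h^S$ and $F=kh$, the rectangle is crossed lengthwise by $\{|F|<M+1\}$ with probability at least $1-C/M$. If $r/K$ is bounded this follows from (A3), so we assume that $r/K$ is large.

Write $\mathsf x$ for the first coordinate, and let $g=M\max(-1,\min(1,4\mathsf x/\eta r))$. Outside $S^K$ we have $F=0$, so there the set $\{F=g\}$ consists of two vertical rays. Call a block \emph{nodal} if it meets $\{F=g\}$. Explore the connected cluster of nodal blocks containing the lower ray, testing a block by revealing $h$ within distance $K$ of it. Stop if a nodal block meeting $\{|\mathsf x|=\eta r\}$ is found.

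If this never happens, the component of $\{F=g\}$ containing the lower ray stays in $\{|\mathsf x|<\eta r\}$. It also contains the upper ray, because $F-g$ has opposite signs to the left and to the right of $S$. Since $|F|\le M$ on it, a neighbourhood of it contains the required crossing. By symmetry of the argument, it remains to bound the probability of stopping at a point $y_*$ with $\mathsf x=\eta r$.

Let $\cF$ be the information revealed, $\cN$ the union of the nodal blocks found, and $\cA=\cN\cup\overline{S^c}$. Let $d=d_0r$, with $d_0$ small. From a fixed finite net, choose a vertex $z\in S$ within $5d$ of $y_*$, with $\mathsf x\ge\eta r+d$ and at distance at least $d$ from $\partial S$. Stop the walk from $z$ at the first vertex $w$ within $20K$ of $\cA$. If $\dist(w,\cN)\le30K$, let $x_w$ be a point of $\cN$ nearest to $w$ among those where $F=g$. Otherwise let $x_w$ be a nearest point outside the interior of $S^K$, so that $F(x_w)=0$.

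With probability at least an absolute $c_0>0$, the first case occurs. Indeed, it is enough for the walk to attempt a loop around $y_*$, or, if $y_*$ is near the top or bottom side, an arc that passes to the left of $y_*$ and ends on that side. By (A4), if $d_0$ is small, $w$ lies in $\{\mathsf x\le\eta r/2\}$ with probability at most $c_0/4$. Denoting by $\mu$ the law of $w$, we get
\[
\sum_w\mu(w)F(x_w)\ge c_0M/2 .
\]
The conditional mean $\E[h\mid\cF]$ is harmonic off the revealed vertices, which lie within $3K$ of $\cN$. Its value at $z$ is thus the $\mu$-average of its values at the points $w$. Its value at $w$ is the conditional mean of the local harmonic extension that appears in $X_Q$, for the block $Q$ containing $w$. Consequently
\[
\Big|\E[h(z)\mid\cF]-\sum_w\mu(w)F(x_w)\Big|\le\E\Big[\sum_j\Phi_j(z)\,\Big|\,\cF\Big],
\]
where $j$ takes boundedly many values, since $d/2\le\dist(z,\cA)\le6d$. Also, $\E[h(z)\mid\cF]$ is the conditional mean at $z$ of the harmonic part of $h$ in $B(z,d/4)$, whose variance is bounded by (A2). Take expectations, use Lemma \ref{l:harm}, and sum over the net. The probability of stopping is at most $C/M$.
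\end{proof}

\subsection{Proofs of Lemmas \ref{l:piv} and \ref{l:pinch}}

\begin{proof}[Proof of Lemma \ref{l:piv}]
Let $\Psi(\sigma)$ be the integral in the statement. The bound is trivial for $\sigma\ge\tau/16$, so let $\sigma<\tau/16$. We use two observations. First, $\Piv(y,\sigma)$ increases with $\sigma$ and depends only on $kh$ outside $B(y,\sigma)$. Second, if $B(y,\sigma)$ is surrounded within $\Sigma^\tau$ by a positive or a negative circuit, adding or removing this disc does not change $Y$.

Let $B_l=B(y,2^{l+3}\sigma)$ for $0\le l\le l_*$, where $l_*$ is the largest integer with $2^{l_*+4}\sigma\le\tau$. The Markov property gives
\[
h=h^{B_0}+\xi_1+\dots+\xi_{l_*}+\xi_*,\qquad\xi_l=h^{B_l}-h^{B_{l-1}} .
\]
Let $\varphi_y\ge0$ be a bump equal to $1$ on $B(y,3\sigma)$, supported in $B(y,4\sigma)$, with $\|\varphi_y\|\asymp1$. Let $Z=(h^{B_0},\varphi_y)/\|\varphi_y\|$. Consider the following bad events.
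\begin{itemize}
\item $\mathcal B_0$: either $|Z|>M$, or $\{|kh^{B_0}|<M\}$ has no circuit in $A(y;\sigma,3\sigma/2)$.
\item $\mathcal B_l$, for $1\le l\le l_*$: the oscillation of $\xi_l$ on $B(y,3\sigma)$ exceeds $2^{-l/2}M/6$.
\item $\mathcal B_*$: the oscillation of $\xi_*$ on $B(y,3\sigma)$ exceeds $M/2$.
\end{itemize}
By Lemma \ref{l:circ} and (A2), we can fix $M$ so that $\Prob[\mathcal B_l]\le\beta_l$, with $\sum_{l\ge0}4^{l+4}\beta_l\le1/2$. Moreover $\Prob[\mathcal B_*]\le C(\sigma/\tau)^2$ by flatness. For $l\ge0$, the event $\mathcal B_l$ is independent of $h$ outside $B_l$, so
\[
\E[\Piv(y,\sigma)\one_{\mathcal B_l}]\le\beta_l\,\E[\Piv(y,2^{l+4}\sigma)].
\]

If no bad event occurs, there is a circuit on which $kh$ stays within $2M$ of a constant. If this constant is at least $2M$ in absolute value, then $\Piv(y,\sigma)=0$. Otherwise $k(h\pm4M\varphi_y)$ has sign $\pm$ on the circuit. Viewing $Y$ as a function of the field, we then have
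\[
\Piv(y,\sigma)\le Y(h-4M\varphi_y)-Y(h+4M\varphi_y).
\]
Condition on the part of $h$ orthogonal to $\varphi_y$. Then $Y$ is a non-increasing function of the standard Gaussian variable $Z$, whose density is bounded below on bounded intervals. Hence the expectation of the right side on $\{|Z|\le M\}$ is at most $-C\partial_{\varphi_y}\E[Y]$, where $\partial_u$ is the derivative under the shift $h\mapsto h+tu$.

The functional $u\mapsto-\partial_u\E[Y]$ is linear, is bounded by $\|u\|$, and is non-negative on non-negative functions supported in $\Sigma^{\tau/2}$. We have $\int_\Sigma\varphi_y\,dy\le C\sigma^2\varphi$ for a bump $\varphi$ supported in $\Sigma^{\tau/2}$ with $\|\varphi\|\le C$. Integrating over $y$ therefore gives
\[
\Psi(\sigma)\le C\sigma^2+\sum_{l=0}^{l_*}\beta_l\Psi(2^{l+4}\sigma).
\]
The finite number $\sup_{K\le\sigma\le\tau}\Psi(\sigma)/\sigma^2$ is thus at most $C$ plus half of itself.
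\end{proof}

\begin{proof}[Proof of Lemma \ref{l:pinch}]
Since $-h$ is also flat, we only consider $O=\{kh>0\}$. Below, $\tau\le r/20$ and $B(x,20\tau)\subset B(x_0,55r)$. Let $\nu(x,\tau)$ be the number of components of $O\cap A(x;\tau/2,10\tau)$ that cross this annulus. Let $\nu'(x,\tau)$ be the same number for $A(x;5\tau,10\tau)$.

Let $V$ be either $A(x;\tau/2,10\tau)$ or $B(x,10\tau)$. Let $Y_0\le\nu'$ count the components of $O\cap V$ that contain a crossing of $A(x;5\tau,10\tau)$. Then $m^{-1}Y_0\one_{\nu'\le m}$ is admissible for $\Sigma=A(x;2\tau,3\tau)$. Writing $\Piv_0$ for the quantity $\Piv$ built from $Y_0$, Lemma \ref{l:piv} gives
\begin{equation}\label{e:akn}
\E\Big[\one_{\nu'\le m}\int_\Sigma\Piv_0(y,\sigma)\,dy\Big]\le Cm\sigma^2\qquad(K\le\sigma\le\tau).
\end{equation}

\medskip\noindent\textit{Step 1: the number of crossings is tight.}
Let $P(t)=\sup_{x,\tau}\Prob[\nu(x,\tau)>t]$. The number $\nu$ is at most one plus the number of zeros of $kh$ on the circle of radius $\tau$. Condition on the part of $h$ orthogonal to a bump of bounded norm that equals $1$ within distance $2K$ of this circle. The coarea formula and (A3) then give $\E[\nu]\le C\max(1,\tau/K)$. In particular $P(t)\le C(r/K)/t$, and $\Prob[\nu>t]\le Ct^{-1/2}$ whenever $\tau t^{-1/2}<K$.

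Otherwise put $\sigma=\tau t^{-1/2}$ and take $V$ to be the annulus. If $n_y$ of the $\nu$ crossing components meet $B(y,\sigma)$, then $\Piv_0(y,\sigma)\ge n_y-1$. Each of them crosses $\Sigma$, so
\[
\int_\Sigma\Piv_0(y,\sigma)\,dy\ge c\nu\sigma\tau-C\tau^2 .
\]
On $\{\nu>t\}$ this is at least $c't\sigma\tau$ for large $t$. With $m=t^{5/4}$, \eqref{e:akn} yields $\Prob[\nu>t,\ \nu'\le m]\le Ct^{-1/4}$.

Finally, $\nu'(x,\tau)$ is at most a sum of boundedly many terms $\nu(x',\tau/8)$, with $|x'-x|=15\tau/2$. Hence, for large $t$,
\[
P(t)\le Ct^{-1/4}+CP(t^{5/4}/C)\le Ct^{-1/4}+CP(t^{9/8}).
\]
Iterate this inequality. The arguments grow doubly exponentially, so the bound $P(t)\le C(r/K)/t$ makes the remainder vanish. We conclude that $P(t)\le Ct^{-1/4}$. Thus $\nu'$ is tight, uniformly in all the scales.

\medskip\noindent\textit{Step 2: counting pinched points.}
Put $\tau=s'r/20$, and cover $B(x_0,50r)$ by $O(s'^{-2})$ annuli $A(x;9\tau/4,11\tau/4)$. Choose $m$ so that all the corresponding $\nu'$ are at most $m$ with probability at least $1-\beta/4$. Take $V$ to be the disc.

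Suppose that $y$ belongs to one of these annuli and is pinched by two components of $O$. For each $y'\in B(y,sr)$, they give two distinct components of $(O\cap V)\setminus B(y',2sr)$. Both are counted by $Y_0$, and they merge when the disc $B(y',2sr)$ is added. So $\Piv_0(y',2sr)\ge1$. By \eqref{e:akn}, on the event that all $\nu'\le m$, a maximal $sr$-separated set of pinched points has expected size at most $Cms'^{-2}$. This bound does not depend on $s$, and the lemma follows from Markov's inequality when $s$ is small.
\end{proof}

\subsection{Proof of Lemma \ref{l:canc}}

Take $v=0$ and measure lengths in units of $r$. We take $r_*$ so large that $K$ is smaller than all the lengths introduced below. Write $F=kh$, which equals $k'h$ outside $B(0,K)$. The \emph{core} is $B(0,1/2)$. ``With high probability'' means that the probability can be made close to one by the choice of constants.

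By Lemma \ref{l:circ} and (A2), with probability at least $1-\beta$ there is a circuit in $A(0;2,3)$ on which $|F-m(0)|<M_0$. If $|m(0)|\ge M_0$, this circuit has constant sign and forces $X=0$. We then take $\cR$ to be this event and $p=0$. From now on $|m(0)|<M_0$.

We shall build pairs of transformations $S^+,S^-$ of the field. Both create four faces of alternating signs around the core. The second also reverses the sign of the field inside, and connects the faces to the outside with a shift by one position. This will reverse the sign of $J$.

\medskip\noindent\textit{Step 1: reversing the sign.}
Write $h=\hh+h^{B(0,33)}$, and let $\chi$ be a smooth cut-off equal to $1$ on $B(0,31)$ and supported in $B(0,32)$. Put
\[
S_0h=\hh-h^{B(0,33)}-2\chi\hh .
\]
Then $S_0h=-h$ on $B(0,31)$ and $S_0h=h$ outside $B(0,33)$. This map is a measure-preserving involution followed, conditionally on $\hh$, by a Cameron--Martin shift. By (A2), the norm and the supremum of the shift are tight. Since $\chi\hh$ is harmonic in $B(0,30)$, the associated density depends only on the field outside the core.

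\medskip\noindent\textit{Step 2: separating the arms.}
Lemma \ref{l:pinch} gives $\eta_1$, and then $\eta$, such that the following holds with high probability.
\begin{itemize}
\item[(R1)] The points of $A(0;2,50)$ that are $(\eta_1,1)$-pinched or $(10\eta,\eta_1/3)$-pinched are covered by discs of total diameter at most $1/10$.
\end{itemize}
Call a circle in $A(0;2,50)$ \emph{clear} if it contains no such point. On (R1), among the circles with a given centre, every interval of radii of length $1/2$ provides a clear one. Let $y$ lie on a clear circle. A negative path with its ends outside $B(y,\eta_1/3)$ can be modified inside this disc so as to avoid the interior of $B(y,10\eta)$, because all its crossings of $A(y;10\eta,\eta_1/3)$ lie in one component. We call this \emph{rerouting at $y$}.

Assume (R1) and $X=1$. Let $\alpha$ be the positive path and $\ell$ the negative loop; we may take them polygonal and in general position. They can only meet in $B(0,K)$. Let $\mathrm w$ be the winding number of $\ell$ modulo $2$. Along $\alpha$ it changes only in $B(0,K)$, and it differs at the two ends. We now select some paths to be \emph{retained}. Their marked endpoints are called \emph{terminals}, and carry the sign of the path.

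\emph{Outer terminals.} Take a clear circle $\cC$ centred at $0$ with radius in $[45,46]$. Let $y_1,y_3$ be the first and last points of $\alpha$ on $\cC$. Retain the parts of $\alpha$ before $y_1$ and after $y_3$. We have $\mathrm w(y_1)\ne\mathrm w(y_3)$. It follows that $|y_1-y_3|>\eta_1$: otherwise, as $y_1$ is not pinched, the two points would be joined by a positive path in $B(y_1,1)$.

Reroute $\ell$ at $y_1$ and $y_3$. This does not change $\mathrm w$ outside the two discs of radius $\eta_1/3$. Following $\alpha$ out of these discs, we see that it does not change $\mathrm w(y_1)$ or $\mathrm w(y_3)$ either. Let $\cC'$ be the concentric circle with radius smaller by $5\eta$, and let $y_1',y_3'$ be the radial projections of $y_1,y_3$ on it. Then $\mathrm w(y_1')\ne\mathrm w(y_3')$, so $\ell$ crosses an arc of $\cC'$ from $y_1'$ to $y_3'$ an odd number of times. Hence $\ell$ has an excursion outside $\cC'$ whose endpoints $y_2,y_4$ alternate with $y_1',y_3'$. Retain it.

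Closing this excursion by the chord $[y_2,y_4]$ gives a loop that meets exactly once the path from $x_1$ to $x_2$ formed by the retained parts of $\alpha$, the radial segments and the chord $[y_1',y_3']$. Therefore:
\begin{equation}\label{e:outer}
\begin{array}{l}
\text{a positive connection in }B(0,50)\text{ between the two retained parts of }\alpha\text{ gives }\Conn;\\
\text{a negative path from }y_2\text{ to }y_4\text{ in }B(0,50)\text{ gives a separating negative loop.}
\end{array}
\end{equation}

\emph{Inner terminals.} Take a clear circle $\cC$ centred at $0$ with radius in $[4,5]$. Some excursion of $\alpha$ inside $\cC$ has endpoints with different values of $\mathrm w$. Retain it. Argue as above, with $\cC'$ of radius larger by $5\eta$, and retain an excursion of the rerouted loop inside $\cC'$. Again we obtain four alternating terminals.

\emph{Junctions.} Both $\alpha$ and $\ell$ cross $A(0;7,28)$, so this annulus has no circuit of constant sign. By (A5), it is crossed by a smooth nodal arc. Choose points $z_1,\dots,z_4$ of this arc with $|z_j|=5+5j$. From $z_j$, draw two paths that leave in the two normal directions and then follow the nodal arc on either side, up to distance $2$. Apart from $z_j$, one is positive and the other negative. Take a clear circle $\cC$ centred at $z_j$ with radius in $[1,3/2]$. Retain the positive path up to its first point $y$ on $\cC$. Reroute the negative path at $y$, and retain it up to its first point on the concentric circle $\cC'$ of radius larger by $5\eta$.

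In each of these six constructions, the retained positive paths stay on one side of $\cC$. The retained negative paths stay on the corresponding side of $\cC'$, and keep at distance at least $10\eta$ from the positive terminals. The \emph{free region} bounded by the six circles $\cC'$ is a disc with five holes. The negative terminals lie on its boundary, and the positive ones are joined to it by radial segments of length $5\eta$.

\medskip\noindent\textit{Step 3: wiring.}
The possible lists of circles and terminals, subject to the separation conditions above, form a compact set. For each list, choose disjoint compact connected sets $\Omega_1,\dots,\Omega_4$, made of the radial segments and of arcs in the free region, as follows. Indices are taken modulo $4$, and $\Omega_j$ has sign $(-1)^{j+1}$.
\begin{itemize}
\item $\Omega_j$ joins an inner terminal and an outer terminal of its own sign.
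\item Inside $A(0;28,40)$, it is a radial segment.
\item Inside $B(0,28)$, it has two branches leading to the terminals of its own sign at the junctions $z_j$ and $z_{j+1}$.
\end{itemize}
This is possible because the inner and outer terminals alternate, and a homeomorphism of the annulus can place the $j$-th junction between $\Omega_{j-1}$ and $\Omega_j$. Define $\Omega_j'$ by joining the part of $\Omega_j$ outside $B(0,40)$ to the part of $\Omega_{j+1}$ inside $B(0,35)$, using four disjoint spirals. Give $\Omega_j'$ the sign $(-1)^{j+1}$.

Each $\Omega_j$ is at positive distance from the others and from the region available to the retained paths of the opposite sign. After a slight thickening around the terminals, the same sets serve for all nearby lists. So a finite family $\Pi$ of wirings suffices. Choose $\eta'\ll\eta$ such that all these distances, and the distances between the $\Omega_j'$, exceed $20\eta'$. By Lemma \ref{l:circ}, (A2) and Step 1, there is $M$ for which the following holds with high probability.
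\begin{itemize}
\item[(R2)] For the centre $z\in A(0;3,50)$ of each square of the grid $\eta'\Z^2$, the annulus $A(z;\eta',3\eta'/2)$ contains a circuit on which $|kh|<M$, and one on which $|kS_0h|<M$.
\end{itemize}
When the annulus lies in $B(0,30)$, we use the same circuit for both fields. Circuits around adjacent centres intersect. So the circuits of the squares meeting a connected set $\Omega$ form a connected set, the \emph{wire} of $\Omega$. It lies within $3\eta'$ of $\Omega$ and meets every retained path whose terminal belongs to $\Omega$.

Let $\varphi_\Omega\in[0,1]$ be a fixed Lipschitz function of the distance to $\Omega$, equal to $1$ up to distance $4\eta'$ and to $0$ beyond $5\eta'$. For each wiring in $\Pi$, put
\[
S^+h=h+M\sum_j(-1)^{j+1}\varphi_{\Omega_j},\qquad S^-h=S_0h+M\sum_j(-1)^{j+1}\varphi_{\Omega_j'} .
\]
Then $S^-h=-S^+h$ on $B(0,31)$. The maps $S^\pm$ are invertible. They transform the field outside the core in a way that depends only on the field outside the core, and they multiply the zero-boundary field of the core by $\pm1$. By (A1), the law of $S^\pm h$ has a density with respect to that of $h$, and this density depends only on the field outside the core. For a large $C_*$, the following holds with high probability.
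\begin{itemize}
\item[(R3)] For every wiring in $\Pi$, the density of the law of $S^\pm h$, evaluated at $S^\pm h$, is at most $C_*$.
\end{itemize}
Let $\cR$ be the intersection of (R1), (R2) and (R3). It is determined by the field outside the core, and $\Prob[\cR]\ge1-\beta$.

\medskip\noindent\textit{Step 4: the effect of the two maps.}
Assume $\cR$ and $X=1$, and use a wiring adapted to the terminals. Under $S^+$, every retained path keeps its sign, the field near each $z_j$ is unchanged, and the wire of $\Omega_j$ has sign $(-1)^{j+1}$. The wires connect the inner retained paths to the outer ones. By \eqref{e:outer},
\begin{equation}\label{e:keep}
X(S^+h)=1 .
\end{equation}

Next, keep the field fixed outside the core and let it vary inside. The wires, the junctions and the outer retained paths are unaffected. Let $G$ be either $kS^+h$ or $k'S^+h$. For almost every field in the core, $0$ is a regular value of $G$ in $B(0,30)$. Let $P_j$ be the union of the wire of $\Omega_j\cap B(0,29)$ and of the two junction paths attached to it, without the points $z_j,z_{j+1}$. We claim that, in the interior of $B(0,30)$,
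\begin{equation}\label{e:bit}
\text{$P_1$ is joined to $P_3$ in $\{G>0\}$,\quad or\quad $P_2$ is joined to $P_4$ in $\{G<0\}$.}
\end{equation}
Indeed, there is a loop running through $z_1,P_1,z_2,P_2,z_3,P_3,z_4,P_4$. It meets $\{G=0\}$ only at the four junctions, where it crosses transversally. The nodal line through $z_1$ separates the open disc, so it passes through a second junction. Its two sides join the sets of equal sign attached to these two junctions. At least one of these two pairs consists of distinct sets, which proves \eqref{e:bit}.

By \eqref{e:outer}, the first alternative in \eqref{e:bit} implies $\Conn$ for $S^+h$, and the second excludes it. For $S^-h$, the field in $B(0,30)$ is $-G$. The wires of the $\Omega_j'$ now attach $P_2,P_4$ to the positive outer paths, and $P_1,P_3$ to the negative one. So the first alternative excludes $\Conn$ for $S^-h$, and the second implies it. Thus $\Conn$ holds for exactly one of $S^+h$ and $S^-h$, whichever of the two kernels is used. Consequently, for almost every field in the core,
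\begin{equation}\label{e:odd}
J(S^+h)+J(S^-h)=0 .
\end{equation}

\medskip\noindent\textit{Step 5: the weight.}
For $\pi\in\Pi$, let $\mathcal E_\pi$ be the event that (R3) holds and that the left side of \eqref{e:odd} has conditional mean zero given the field outside the core. Let $p$ be the density, with respect to the law $\Prob$ of $h$, of the measure
\[
c\sum_{\pi\in\Pi}\Big((S^+_\pi)_*(\one_{\mathcal E_\pi}\Prob)+(S^-_\pi)_*(\one_{\mathcal E_\pi}\Prob)\Big),\qquad c=\frac1{2|\Pi|C_*}.
\]
By (R3) we have $p\le1$, and $p$ depends only on the field outside the core. By the definition of $\mathcal E_\pi$, $\E[pJ]=0$. Finally, \eqref{e:keep} and \eqref{e:odd} give
\[
\E[pX]\ge c\sum_\pi\E\big[\one_{\mathcal E_\pi}X(S^+_\pi h)\big]\ge c\,\E[X\one_\cR].\tag*{\qed}
\]

\section{Proofs of Proposition \ref{p:barrier} and Theorem \ref{t:main}}\label{s:end}

\subsection{A barrier for the lattice field}

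We use the following theorem of Schramm and Sheffield \cite[Theorems 1.2 and 1.3]{SS1}. The value of $\lambda$ is identified in \cite{SS2}.

\begin{theorem}\label{t:SS}
Split $\partial\cT$ into two arcs, and let $b\ge\lambda$. Consider the lattice GFF in $R\cT$ with boundary values $-\lambda$ on the first arc and $b$ on the second. As $R\to\infty$, the interface between the negative and positive vertices that joins the endpoints of the arcs, rescaled by $1/R$, converges in law to SLE$_4(b/\lambda-1)$ for the uniform distance.
\end{theorem}

\begin{lemma}\label{l:lattice}
Let $b>\lambda$, $\beta>0$, and let $E_1\subset\cT$ be a closed Jordan domain. There are a circuit $E_2\subset\cT$ surrounding $E_1$ and $\delta_0>0$ with the following property. For large $R$, with probability at least $1-\beta$, the field $h^{R\cT}+b$ has no lattice path of negative vertices from $RE_1^{2\delta_0}$ to $RE_2^{2\delta_0}$.
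\end{lemma}

\begin{proof}
Consider first the curve $\gamma$ of Theorem \ref{t:level} in the upper half-plane, with $\partial_-=(-1,1)$. At a point $z$, the mean of $b-h$ is $b+\lambda$ times the harmonic measure of $\partial_-$. Given $\gamma$, its conditional mean is at least $b-\lambda$ times the probability that Brownian motion from $z$ hits the closed region under $\gamma$ before leaving the half-plane. Take $z=iy$ and multiply by $y$. As $y\to\infty$, the first quantity stays bounded, while the lower limit of the second is at least $c(b-\lambda)\diam(\gamma)$. By Fatou's lemma, $\E[\diam(\gamma)]<\infty$, so that $\Prob[\diam(\gamma)>t]=o(1/t)$.

Now identify $\cT$ conformally with $\D$. Take $n$ boundary arcs $I$ of length $4\pi/n$ whose middle halves cover the circle. Let $\gamma_I$ be the curve corresponding to $\partial_-=I$. By the previous estimate, it comes within a fixed small distance of $E_1$ with probability $o(1/n)$. Fix $n$ so that the sum of these probabilities is less than $\beta/4$. Each $\gamma_I$ stays at positive distance from the middle half of $I$. So we can choose $E_2$ close to the boundary, and $\delta_0$ small, such that the following holds for each $I$, up to a total error probability of $\beta/2$. The curve $\gamma_I$ separates $E_1^{3\delta_0}$ from the part of $E_2^{3\delta_0}$ lying near the middle half of $I$.

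By Theorem \ref{t:SS}, the same holds for the lattice interfaces when $R$ is large, with $2\delta_0$ in place of $3\delta_0$. Along each interface runs a path of positive vertices from boundary to boundary. The field $h^{R\cT}+b$ is obtained from each of these fields by adding a non-negative harmonic function, so all these paths are positive for it. They block every negative path.
\end{proof}

\subsection{Proof of Proposition \ref{p:barrier}}

\textit{Step 1: the case $b>\lambda$.}
By conformal invariance we may take $D=\cT$. Choose a closed Jordan domain $E_1$ containing $E$, and take $E_2,\delta_0$ from Lemma \ref{l:lattice}. Let $\tilde h=h^{R\cT}+b$.

Let $k^0$ be a $1$-kernel in which $k^0_z$ is supported in a small neighbourhood of the hexagonal dual cell of $z$. Two such supports meet only for equal or adjacent vertices. So a negative path for $k^0\tilde h$ is accompanied by a lattice path of negative vertices. For $j\ge1$, let $k^j$ be the convolution of $k^0$ with a fixed non-negative bump dilated to radius $2^j$. Let $k^*$ be the kernel for which $k^*\tilde h(Rx)=\int\rho_\eps(x,y)\tilde h(Ry)\,dy$. Finally, let $2^{j_*}\asymp\eps R$.

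Any two consecutive terms of the list $k^*,k^{j_*},\dots,k^1,k^0$ are $K$-kernels with a common constant, where $K\asymp2^j$ for the corresponding index $j$. Apply Theorem \ref{t:key} to $-\tilde h$ along this list. Both the errors and the enlargements add up to at most $C\sum_{j\le j_*}(2^j/R)^\theta\le C\eps^\theta$. For $\eps$ small and then $R$ large, Lemma \ref{l:lattice} gives
\[
\Prob[\Cross_0(-k^*\tilde h)]\le\beta+C\eps^\theta .
\]
With $\eps$ fixed and $R\to\infty$, the field $k^*\tilde h(R\,\cdot)$ converges in law to $f_\eps$, locally in $C^1$; see (A1). The existence of a negative path from $E_1$ to $E_2$ is an open condition. So it has probability at most $\beta+C\eps^\theta$ for $f_\eps$. In the absence of such a path, (A5) provides a positive circuit that surrounds $E_1$ and lies in a fixed compact neighbourhood of the region bounded by $E_2$.

\medskip\noindent\textit{Step 2: the case $b=\lambda$.}
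Take $D=\D$. We use the two-valued sets of Aru, Sep\'ulveda and Werner \cite{ASW}. For $t>0$, the field $h-\lambda$ has a local set whose complementary components are simply connected. Given this set, $h-\lambda$ is a GFF in each component, with constant boundary value $-2\lambda$ or $t$. Let $O$ be the component of the origin. Its value is $t$ with probability $2\lambda/(2\lambda+t)$. Minus the logarithm of its conformal radius is distributed as a constant multiple of the exit time of Brownian motion from $(-2\lambda,t)$.

Thus, as $t\to0$, with probability tending to one, $O$ contains $E$ and $h$ has boundary value $\lambda+t$ in $O$. Apply Step 1 in $O$, conditionally on the local set. The resulting random compact set is contained in a deterministic compact subset of $\D$ with probability close to one. Fatou's lemma concludes the proof.\qed

\subsection{Conclusion: proof of Theorem \ref{t:main}}

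Let $a_1,a_2$ be the endpoints of $\gamma$. We choose $\delta_1\gg s'\gg s\gg\delta_2\gg\eta_0$ in this order, with $\delta_1\ll\delta$. Each choice is made outside an event of probability much smaller than $\delta$. We then fix $\eta<\eta_0$ and take $\eps$ small. By (A5), the components of $\{f_\eps=0\}\cap\D_\eta$ are smooth circuits, or smooth arcs with both ends on $\partial\D_\eta$.

\medskip\noindent\textit{Step 1: confining the nodal lines.}
Given $\gamma$, the field has constant boundary value $\pm\lambda$ in $D_\pm$. Proposition \ref{p:barrier} and its mirror image give a positive circuit $\Gamma_+\subset D_+$ and a negative circuit $\Gamma_-\subset D_-$. They lie in the interior of $\D_{\eta_0}$, and together surround all points at distance more than $\delta_2$ from $\gamma\cup\partial\D$.

Call a nodal component \emph{exterior} if it lies outside both circuits. Every component meeting $\partial\D_\eta$ is exterior, and exterior components stay within $\delta_2$ of $\gamma\cup\partial\D$. Some component separates $\Gamma_+$ from $\Gamma_-$ in $\D_\eta$. It is exterior and has diameter greater than $\delta$.

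\medskip\noindent\textit{Step 2: nodal lines do not follow the boundary.}
Divide $\partial_+$ into arcs $I$ of length at most $\delta_1$. For each of them, $h$ is the sum of a non-negative harmonic function and of a GFF with boundary values $\lambda$ on $I$ and $-\lambda$ elsewhere. The level line of this GFF cuts off a domain $O_I$, adjacent to $I$, in which its boundary value is $\lambda$.

If $\delta_2$ is small, $O_I$ reaches deeper than $2\delta_2$ into $\D$, and its part within $2\delta_2$ of $\partial\D$ stays within $\delta_1$ of $I$. Apply Proposition \ref{p:barrier} in $O_I$ to a compact connected set reaching from depth less than $\eta$ to depth more than $2\delta_2$. The resulting circuit is positive for $f_\eps$ as well, and crosses the layer $\D_\eta\setminus\D_{2\delta_2}$ near $I$. Do the same on $\partial_-$ with negative circuits.

Nodal arcs within this layer therefore have diameter $O(\delta_1)$. Moreover, if $\delta_2$ is small, the layer meets $\gamma^{\delta_2}$ only within $\delta_1$ of $a_1$ and $a_2$. So an exterior component of diameter greater than $\delta$ lies in $\gamma^{\delta_2}$, apart from pieces within distance $O(\delta_1)$ of $a_1$ or $a_2$.

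\medskip\noindent\textit{Step 3: nodal lines follow $\gamma$ only once.}
The conclusion of Lemma \ref{l:pinch} also holds for $f_\eps$ on compact subsets of $\D$. To see this, use local absolute continuity to replace $h$ by a zero-boundary GFF in a large triangle. Then let the mesh tend to zero with $\eps$ fixed. Since $0$ is a regular value, a point that is pinched for the limit is pinched for the approximations, with radii changed by a factor $2$. Hence, given $s'$, we can choose $s$ so that no subarc of $\gamma$ of diameter $s'$, outside $B(a_1,\delta_1)\cup B(a_2,\delta_1)$, consists of $(s,s')$-pinched points.

As $\gamma$ is simple, for $\delta_2$ small every arc in $\gamma^{\delta_2}$ stays within $s/2$ of $\gamma(t(\cdot))$, for some continuous function $t$. Suppose that a stretch of $\gamma$ of diameter $\delta_1$, outside these two discs, is traversed twice in this sense, by one nodal component or by two. Consider a subarc of diameter $s'$ of this stretch, at distance more than $2s'$ from its two ends. For each point $y$ of this subarc, the annulus $A(y;s,s')$ is crossed by four disjoint nodal arcs. They cut it into four sectors, and their positive sides lie in at least two different sectors. So $y$ is pinched, which is a contradiction.

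By Step 2, an exterior component of diameter greater than $\delta$ therefore cannot be a circuit, nor an arc with both ends near the same $a_i$. It is an arc from near $a_1$ to near $a_2$, with its ends on $\partial\D_\eta$, and it never backtracks along a stretch of diameter $\delta_1$. It is thus at uniform distance less than $\delta$ from $\gamma$ when $\delta_1$ is small. There is at most one such component, and by Step 1 there is at least one.\qed

\appendix

\section{Standard facts about the lattice free field}

We refer to \cite{She} for the free field and to \cite{LL} for discrete potential theory.

\paragraph{(A1) Markov property and shifts.}
If $B\subset V$, then $h^V=h^B+\hh$, where $\hh$ is harmonic in $B$ and agrees with $h^V$ outside $B$, and $h^B$ is independent of $\hh$. We call $\hh$ the harmonic part in $B$. The same holds for the unrevealed set of an exploration whose decisions depend only on revealed values.

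If $u$ vanishes outside $V$, the law of $h^V+u$ has density $\exp((h^V,u)-\|u\|^2/2)$. Hence $\partial_u\E[Y]=\E[Y(h^V,u)]$, which is at most $\|u\|$ in absolute value when $0\le Y\le1$.

In a lattice polygon, the lattice field is the orthogonal projection of the continuum field on piecewise affine functions. As the mesh tends to zero, its averages against smooth kernels converge together with their derivatives.

\paragraph{(A2) Harmonic parts.}
Let $\hh$ be the harmonic part of $h^V$ in $B(y,r)\subset V$, and fix $a<1$. Then $r\sup_{B(y,ar)}|\nabla\hh|$ has Gaussian tails, with constants depending only on $a$. Moreover, $\mathrm{Var}(\hh(y))\le C\log(2+\diam(V)/r)$.

Indeed, harmonic extension decreases the Dirichlet energy, so interior estimates bound the $j$-th differences of the extension of $u$ by $Cr^{-j}\|u\|$. The variance of a linear functional of $h^V$ is at most the square of its norm. The first claim follows from Dudley's bound and Gaussian concentration. The second is the usual estimate for the Green function.

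\paragraph{(A3) Kernels.}
The Poincar\'e inequality gives $|\nabla ku(x)|\le CK^{-1}\|\nabla u\|_{L^2(B(x,4K))}$. Hence $\E|\nabla kh^V(x)|^2\le CK^{-2}$, and the oscillation of $kh^V$ on a disc of radius $K$ has uniform Gaussian tails. Moreover, $\mathrm{Var}(kh^V(x))\le C\log(2+\diam(V)/K)$.

Let $Q$ be a square of side $K$ and centre $y$, and let $\mathfrak u$ be the harmonic extension of $u$ into $B(y,5K)$. Put
\[
X_Q(u)=\sup\big\{|\mathfrak u(w)-ku(x)|:\ w\in Q\cap\T,\ x\in B(y,40K)\big\}.
\]
The same arguments give $X_Q(u)\le C\|\nabla u\|_{L^2(B(y,50K))}$ and $\E[X_Q(h^V)]\le C$.

\paragraph{(A4) Weak Beurling estimate.}
Let a connected set cross $A(y;r,r')$, with $r\ge1$. The probability that the simple random walk crosses this annulus, in either direction, without coming within distance $1$ of the set is at most $C(r/r')^c$. This is because the walk closes a loop in each dyadic annulus with probability bounded below.

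\paragraph{(A5) Regular values.}
On a compact region away from the boundary, each of our smooth fields is the sum of a smooth function and an independent non-degenerate Gaussian constant. To see this, split off the component along a bump equal to $1$ near the region. By Sard's theorem, $0$ is almost surely a regular value of the field and of its restriction to a given circle.

\end{document}
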